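\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title[H\"older regularity and convexity]{H\"older regularity and convexity for nonlocal $W^{s,1}$-minimizers}
\author{Claude}
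\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that minimizers of the fractional total variation denoising functional inherit the local modulus of continuity of the datum, up to a universal Lipschitz error, in every dimension and for every $0<s<1$. Local H\"older regularity was known only in the plane and for exponents above $1-s$. We then show that every bounded convex domain has exactly one fractional Cheeger set, and that this set is convex. Both proofs start from a weak Harnack inequality for the overlap of two subminimizers. This inequality also gives the strict maximum principle for nonlocal minimal surfaces with merely measurable translation invariant kernels.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 2021, Novaga--Onoue \cite{NO23} considered the following nonlocal version of total variation denoising: given $0<s<1$ and a bounded $f\in L^2(\R^n)$, minimize
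\begin{equation}\label{ROF}
\frac12\int_{\R^n}\int_{\R^n}\frac{|u(x)-u(y)|}{|x-y|^{n+s}}\,dx\,dy+\frac12\int_{\R^n}(u-f)^2\,dx .
\end{equation}
They proved that if $n=2$ and $f$ is locally $\beta$-H\"older continuous with $1-s<\beta\le1$, then so is the minimizer. Their argument needs regular level sets, and in higher dimensions the level sets may be singular. The cases $n\ge3$ and $\beta\le 1-s$ were left open. For the local total variation, see \cite{CCN11,Me18,Po21}. Our first aim is to settle the remaining cases. Our second aim is to prove the uniqueness and convexity of fractional Cheeger sets in convex domains.

The method comes from Lahti--Li--Nguyen \cite{LLN26}. They observe that the flux of the $W^{s,1}$-energy is only a sign, so that the Caccioppoli inequality needs no information on the size of $u$ far away. A De Giorgi iteration then shows that a subminimizing set of small measure in a ball is empty in a smaller ball, and this gives semicontinuity. We run the same scheme on the \emph{overlap of two} subminimizers. This is what turns semicontinuity into continuity.

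We work with general kernels. Let $n\ge2$, $0<s<1$, $\Lambda\ge1$, and let $K$ be an even measurable function with
\[
\Lambda^{-1}|z|^{-n-s}\le K(z)\le\Lambda|z|^{-n-s},\qquad z\in\R^n\setminus\{0\}.
\]
We call $K$ \emph{homogeneous} if $K(rz)=r^{-n-s}K(z)$ for all $r>0$, and \emph{regular} if in addition it is $\Lambda$-Lipschitz on the unit sphere. The kernel in \eqref{ROF} is regular. For measurable sets we write $E^c:=\R^n\setminus E$ and
\[
L(A,E):=\int_A\int_EK(x-y)\,dx\,dy,\qquad P(E):=L(E,E^c).
\]
We denote by $\spt E$ the closed set of points $x$ such that $|E\cap B(x,r)|>0$ for all $r>0$. The size of a set as seen from $B(x,r)$ is measured by
\[
\mu_{x,r}(E):=r^s\int_E\frac{dy}{(r+|y-x|)^{n+s}} .
\]

Let $\Omega\subset\R^n$ be open and let $\phi\in C(\Omega)$. A measurable set $E$ is a \emph{$\phi$-subminimizer} in $\Omega$ if for every measurable $A\subset E$ with $A\Subset\Omega$, we have $L(A,E^c)<\infty$ and
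\begin{equation}\label{sub}
L(A,E^c)\le L(A,E\setminus A)+\int_A\phi\,dx .
\end{equation}
This says that removing $A$ does not lower $P(E)-\int_E\phi$. If $E$ is a nonlocal minimal set in the sense of \cite{CRS10}, then $E$ and $E^c$ are $0$-subminimizers.

Our first result says that two subminimizers which leave a gap between them cannot overlap only slightly.

\begin{theorem}[Weak Harnack inequality for two sets]\label{thm-harnack}
Let $E$ be a $\phi_E$-subminimizer and $D$ a $\phi_D$-subminimizer in $B(x,r)$. If $|E\cap D\cap B(x,r/2)|>0$, then
\[
\mu_{x,r}\big((E\cup D)^c\big)\le \frac{\Lambda r^s}{2}\sup_{B(x,r)}(\phi_E+\phi_D)+C\,\mu_{x,r}(E\cap D)^{\frac{1-s}{n}},
\]
where $C$ depends only on $n$, $s$ and $\Lambda$.
\end{theorem}

\begin{corollary}[Strict maximum principle]\label{cor-smp}
Let $E$ be a $\phi_E$-subminimizer and $D$ a $\phi_D$-subminimizer in $\Omega$, with $|E\cap D|=0$. If $x\in\Omega\cap\spt E\cap\spt D$, then
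\[
\frac2\Lambda\int_{(E\cup D)^c}\frac{dy}{|x-y|^{n+s}}\le\phi_E(x)+\phi_D(x).
\]
In particular, two nonlocal minimal sets $E\subset F$ coincide up to a null set as soon as $\spt E$ meets $\spt F^c$ in $\Omega$.
\end{corollary}

For $K(z)=|z|^{-n-s}$, the last statement is a theorem of Dipierro--Savin--Valdinoci \cite{DSV23}. Their proof combines a blow-up analysis with the Harnack inequality of Cabr\'e--Cozzi \cite{CC19}. Ours uses no regularity of the sets or of the kernel. For other recent results on ordered nonlocal minimal surfaces, see \cite{DFV26}.

Let $\lambda\ge0$ and $f\in C(\Omega)$. A measurable $u\colon\R^n\to\R$ is a \emph{$(\lambda,f)$-minimizer} in $\Omega$ if $u\in W^{s,1}_{\rm loc}(\Omega)$ and
\begin{equation}\label{min}
\frac12\iint\big(|\Delta u|-|\Delta(u+\eta)|\big)K(x-y)\,dx\,dy\le\lambda\int_\Omega\eta\Big(u-f+\frac\eta2\Big)\,dx
\end{equation}
for every bounded $\eta\in W^{s,1}(\R^n)$ with compact support in $\Omega$. Here $\Delta u:=u(x)-u(y)$. The minimizer of \eqref{ROF} is a $(1,f)$-minimizer in every open set where $f$ is continuous. The case $\lambda=0$ contains the Euclidean $s$-minimizers of \cite{LLN26}. We write $u^*$ and $u_*$ for the essential upper and lower limits of $u$.

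\begin{theorem}[Modulus of continuity]\label{thm-modulus}
Let $u$ be a $(\lambda,f)$-minimizer in $\Omega$.
\begin{enumerate}
\item\label{mod-a} The function $u$ is locally bounded in $\Omega$. It has a representative that is continuous in $\Omega$ if $\lambda>0$, or if the essential range of $u$ on $\R^n$ is an interval.
\item\label{mod-b} Let $K$ be regular. There is $C=C(n,s,\Lambda)$ such that if $B(x,R)\subset\Omega$ and $|x-y|\le R/C$, then
\[
\lambda\big(u^*(x)-u_*(y)\big)+\frac{\mu_{x,R}(\{u_*(y)<u<u^*(x)\})}{CR^s}\le\lambda\,\omega(|x-y|)+C\frac{|x-y|}{R^{1+s}},
\]
where $\omega(d):=\sup\{|f(x')-f(y')|:x',y'\in B(x,R),\ |x'-y'|\le d\}$.
\end{enumerate}
\end{theorem}

For the minimizer of \eqref{ROF}, the theorem gives
\[
|u(x)-u(y)|\le\omega(|x-y|)+CR^{-1-s}|x-y| .
\]
Hence $f\in C^{0,\beta}_{\rm loc}(\Omega)$ implies $u\in C^{0,\beta}_{\rm loc}(\Omega)$ for all $n\ge2$, $0<s<1$ and $0<\beta\le1$. The right-hand side contains neither a tail nor any norm of $u$. The coefficient $1$ of $\omega$ is optimal, because every continuous monotone function $f$ of $x_1$ is itself a $(\lambda,f)$-minimizer.

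When $\lambda=0$, Bucur--Dipierro--Lombardini--Valdinoci \cite{BDLV25} proved interior continuity under structural assumptions on the domain and the exterior datum. We obtain Lipschitz continuity.

\begin{corollary}\label{cor-lip}
Let $K$ be regular and let $\Omega$ be a bounded Lipschitz domain such that $\R^n\setminus\overline\Omega$ is connected. If a $(0,0)$-minimizer in $\Omega$ is locally Lipschitz in $\R^n\setminus\overline\Omega$, then it is locally Lipschitz in $\Omega$.
\end{corollary}

A \emph{Cheeger set} of a bounded open set $\Omega$ is a minimizer of $P(E)/|E|$ among the sets $E\subset\Omega$ of positive measure. This fractional problem was introduced by Brasco--Lindgren--Parini \cite{BLP14}. For the classical perimeter, the Cheeger set of a convex domain is unique and convex \cite{CCN07,AC09}, and the convex domains that are their own Cheeger sets are characterized by a curvature bound \cite{Gi78,ACC05}. As far as we know, the fractional counterparts have remained open, even in the plane. Below, $H_\Omega$ is the nonlocal mean curvature defined in Subsection \ref{sec-curv}, and sets are identified up to null sets.

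\begin{theorem}[Cheeger sets of convex domains]\label{thm-cheeger}
Let $K$ be homogeneous and let $\Omega$ be a nonempty bounded convex open set. Then:
\begin{enumerate}
\item\label{ch-a} for every concave $\phi\colon\R^n\to\R$, the functional $P(E)-\int_E\phi$ has at most one minimizer of positive measure among the subsets of $\Omega$, and any such minimizer is convex;
\item\label{ch-b} $\Omega$ has exactly one Cheeger set $C_\Omega$, and it is convex;
\item\label{ch-c} $C_\Omega=\Omega$ if and only if $H_\Omega\le P(\Omega)/|\Omega|$ on $\partial\Omega$;
\item\label{ch-d} if $|C_\Omega|\le v\le|\Omega|$, then $P$ has exactly one minimizer among the subsets of $\Omega$ of measure $v$, and it is convex.
\end{enumerate}
\end{theorem}

We do not treat the volumes $v<|C_\Omega|$ in \ref{ch-d}.

Theorems \ref{thm-modulus}\ref{mod-b} and \ref{thm-cheeger} use once more that the flux is a sign. If $\Pi$ is a tangent half-space of $E$, then $\one_\Pi-\one_E$ has a fixed sign on each side of $\partial\Pi$. We can therefore move the two sides by different maps, each in the direction that lowers the curvature.

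Several other ingredients are borrowed. For a single set, the iteration goes back to the density estimates in \cite{CRS10}. The interaction between a minimizer and its translate is exploited in \cite{CSV19}. Comparison through neighbourhoods of variable width is an idea from \cite{Ca87,Il96}. The behaviour of nonlocal curvature under convex combinations of convex sets is used in \cite{CNR17}. For the classical perimeter, an infinitesimal deformation of a minimizer towards its convex hull is used in \cite{DG22}.

\section{Preliminaries}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$, $s$ and $\Lambda$. We put $B_r:=B(0,r)$, $\mu:=\mu_{0,1}$ and $\cK(A):=\int_AK(z)\,dz$. The measure $\mu$ is finite, and $\mu\le\Lambda\cK$. Since $0<s<1$, polar coordinates give
\begin{equation}\label{cutoff}
\int_{\R^n}\min\{|z|,1\}K(z)\,dz\le C
\end{equation}
and, for a unit vector $\nu$, $t>0$ and $0<\delta\le\infty$,
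\begin{equation}\label{slab}
\cK\big(\{z\in B_\delta:|z\cdot\nu|\le t|z|\min\{|z|,1\}\}\big)\le Ct\min\{\delta,1\}^{1-s}.
\end{equation}

If $E$ is a $\phi$-subminimizer in $B(x,r)$, then $(E-x)/r$ is an $r^s\phi(x+r\,\cdot)$-subminimizer in $B_1$ for the kernel $r^{n+s}K(r\,\cdot)$, which satisfies the same assumptions as $K$. Moreover, $\mu_{x,r}(E)=\mu((E-x)/r)$. We use this scaling freely.

\subsection{Nonlocal minimizers and their level sets}

\begin{lemma}\label{lem-level}
Let $u$ be a $(\lambda,f)$-minimizer in $\Omega$ and let $a\in\R$. Then $\{u>a\}$ is a $\lambda(f-a)$-subminimizer and $\{u<a\}$ is a $\lambda(a-f)$-subminimizer in $\Omega$.
\end{lemma}

\begin{proof}
Since $-u$ is a $(\lambda,-f)$-minimizer, it is enough to consider $E:=E_a$, where $E_t:=\{u>t\}$. Let $G\Subset\Omega$ with $P(G)<\infty$, let $\eps>0$, and put $v:=\min\{(u-a)_+,\eps\}$. The function $\eta:=-v\one_G$ is admissible in \eqref{min}. Both $v$ and $u-v$ are nondecreasing functions of $u$, so $|\Delta u|=|\Delta v|+|\Delta(u-v)|$. As $u+\eta=(u-v)+v\one_{G^c}$, we get
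\[
|\Delta u|-|\Delta(u+\eta)|\ge|\Delta v|-|\Delta(v\one_{G^c})|.
\]
The right-hand side vanishes on $G^c\times G^c$, and elsewhere both of its terms are integrable against $K$. Also $\eta(u-f+\eta/2)\le v(f-a)\one_G$, because $u\ge a+v$ where $v>0$. Thus \eqref{min} and the layer cake formula give
\[
\int_a^{a+\eps}L(E_t\cap G,E_t^c)\,dt\le\int_a^{a+\eps}\Big(L(E_t\cap G,E_t\setminus G)+\lambda\int_{E_t\cap G}(f-a)\,dx\Big)dt .
\]
We have $\one_{E_t}\to\one_E$ pointwise as $t\downarrow a$. Divide by $\eps$ and let $\eps\to0$, using Fatou's lemma on the left and dominated convergence on the right. This yields
\[
L(E\cap G,E^c)\le L(E\cap G,E\setminus G)+\lambda\int_{E\cap G}(f-a)\,dx<\infty .
\]
Now let $A\subset E$ with $A\Subset\Omega$. Taking for $G$ a finite union of balls that covers $A$, we see that $L(A,E^c)<\infty$. If $L(A,E\setminus A)=\infty$, then \eqref{sub} is trivial. Otherwise $P(A)<\infty$, and we take $G=A$.
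\end{proof}

\subsection{Nonlocal mean curvature}\label{sec-curv}

For $0<\delta\le1$, let $K_\delta:=K\one_{B_\delta^c}$ and
\[
H^\delta_E(x):=\int_{\R^n}\big(1-2\,\one_E(x+z)\big)K_\delta(z)\,dz .
\]
We say that $E$ has an \emph{exterior ball} at $x$, with radius $r$ and unit normal $\nu$, if $|E\cap B(x+r\nu,r)|=0$. In this case put $A:=E-x$ and $\Pi:=\{z:z\cdot\nu<0\}$. Since $K$ is even, $H^\delta_E(x)=2\int(\one_\Pi-\one_A)K_\delta$. Up to a null set, $A\setminus\Pi$ lies in $\{0\le z\cdot\nu\le|z|^2/(2r)\}$. By \eqref{slab}, it follows that $\cK(A\setminus\Pi)<\infty$ and
\begin{equation}\label{almost-monotone}
H_E^{\delta'}(x)\ge H_E^\delta(x)-C\delta^{1-s}/r\qquad\text{for }0<\delta'<\delta\le1 .
\end{equation}
The \emph{nonlocal mean curvature} of $E$ at $x$ is
\begin{equation}\label{curv}
H_E(x):=\lim_{\delta\to0}H_E^\delta(x)=2\cK(\Pi\setminus A)-2\cK(A\setminus\Pi)\in(-\infty,\infty].
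\end{equation}

The next lemma is the Euler--Lagrange inequality of \cite{CRS10}. To cover our kernels, we include a proof by the calibration argument of \cite{Ca20}.

\begin{lemma}\label{lem-EL}
Let $E$ be a $\phi$-subminimizer in $\Omega$ with an exterior ball at $x\in\Omega\cap\spt E$. Then $H_E(x)\le\phi(x)$.
\end{lemma}

\begin{proof}
After removing a null set from $E$, choose $r>0$ so small that $E\cap B(x+2r\nu,2r)=\emptyset$ and $B(o,2r)\Subset\Omega$, where $o:=x+r\nu$. For $0<\eps<r$, let $A:=E\cap B(o,r+\eps)$. Then $|A|>0$, and $A$ shrinks to $x$ as $\eps\to0$. For $y\in A$, the set $E_y:=E\setminus B(o,|y-o|)$ has an exterior ball at $y$ of radius at least $r$. For a.e.\ $w$,
\[
1-2\,\one_{E_y}(w)=\one_{E^c}(w)-\one_{E\setminus A}(w)+\one_A(w)\sgn(|y-o|-|w-o|).
\]
Multiply by $K_{\delta'}(y-w)$ and integrate over $y\in A$ and $w\in\R^n$. The last term drops out by antisymmetry. Hence
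\[
\lim_{\delta'\to0}\int_AH^{\delta'}_{E_y}(y)\,dy=L(A,E^c)-L(A,E\setminus A)\le\int_A\phi\,dy,
\]
and \eqref{almost-monotone} gives
\[
\frac1{|A|}\int_AH^\delta_{E_y}(y)\,dy\le\sup_A\phi+C\delta^{1-s}/r .
\]
Since $K_\delta\in L^1\cap L^\infty$ and $E\setminus E_y\subset A$, the integrand tends to $H_E^\delta(x)$ as $\eps\to0$, uniformly in $y\in A$. We let $\eps\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Obstacle problem}\label{sec-obstacle}

We use two standard facts, see \cite[Theorems 6.5 and 7.1]{DPV12}. First,
\begin{equation}\label{iso}
P(E)\ge c|E|^{1-s/n}\qquad\text{for bounded }E .
\end{equation}
Second, a sequence of subsets of a fixed ball on which $P$ is bounded has a subsequence converging in $L^1$. By Fatou's lemma, $P$ is lower semicontinuous under this convergence. A pointwise comparison of the integrands gives
\begin{equation}\label{submod}
P(E\cup F)+P(E\cap F)\le P(E)+P(F).
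\end{equation}
For $\phi\in C(\R^n)$, we write $\cF_\phi(E):=P(E)-\int_E\phi\,dx$.

\begin{lemma}\label{lem-obstacle}
Let $U$ be bounded and open, and let $E\subset U$ with $P(E)<\infty$. Then $\cF_\phi$ has a minimizer among the sets $F$ with $E\subset F\subset U$. For every such minimizer, $F^c$ is a $(-\phi)$-subminimizer in $U$. If $E=\emptyset$, then also $F$ is a $\phi$-subminimizer in $\R^n$.
\end{lemma}

\begin{proof}
Existence follows from compactness and lower semicontinuity. If $P(F)<\infty$ and $A\subset F$, then $P(F)-P(F\setminus A)=L(A,F^c)-L(A,F\setminus A)$. Comparing $F$ with $F\setminus A$ gives the last claim. The same identity for $F^c$ and a comparison of $F$ with $F\cup A$, where $A\subset U\setminus F$, give the remaining claim.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm-harnack}}

We begin with a Caccioppoli inequality for the overlap. Its main feature is that the overlap appears in \emph{both} arguments of the interaction term on the right.

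\begin{lemma}\label{lem-cacc}
Let $E$ be a $\phi_E$-subminimizer and $D$ a $\phi_D$-subminimizer in $B_1$. Put $W:=E\cap D$ and $N:=(E\cup D)^c$. Then for $0<r<1$,
\[
L(W\cap B_r,N)\le L(W\cap B_r,W\setminus B_r)+\frac12\int_{W\cap B_r}(\phi_E+\phi_D)\,dx .
\]
\end{lemma}

\begin{proof}
With $A:=W\cap B_r$, the inequality \eqref{sub} for $E$ and for $D$ reads
\begin{align*}
L(A,N)+L(A,D\setminus E)&\le L(A,E\setminus D)+L(A,W\setminus B_r)+\int_A\phi_E\,dx,\\
L(A,N)+L(A,E\setminus D)&\le L(A,D\setminus E)+L(A,W\setminus B_r)+\int_A\phi_D\,dx .
\end{align*}
The left-hand sides are finite, so we may add and cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-harnack}]
By scaling, we may assume that $B(x,r)=B_1$. Let $W$ and $N$ be as above, and put
\[
\gamma:=\frac{1-s}{n},\qquad\delta:=\frac{\mu(N)}{\Lambda}-\frac12\sup_{B_1}(\phi_E+\phi_D).
\]
We must show that $|W\cap B_{1/2}|=0$ if $\delta>C_0\mu(W)^\gamma$ for a sufficiently large $C_0=C_0(n,s,\Lambda)$. For $x\in B_1$ we have $K(x-y)\ge\Lambda^{-1}(1+|y|)^{-n-s}$. Hence Lemma \ref{lem-cacc} gives
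\begin{equation}\label{cacc}
\delta\,|W\cap B_r|\le L(W\cap B_r,W\setminus B_r),\qquad 0<r<1 .
\end{equation}
For $j\ge0$, let $r_j:=\frac12+2^{-j-1}$, $W_j:=W\cap B_{r_j}$ and $m_j:=|W_j|$. Put $k:=\max\{1/\gamma,n+2\}$ and $\eps:=2^{k+n+s}\mu(W)$. We show by induction that
\begin{equation}\label{induction}
m_i\le\eps\,2^{-ki}\qquad\text{for all }i\ge0 .
\end{equation}
This holds for $i=0,1$, because $m_1\le m_0\le2^{n+s}\mu(W)$. Suppose that it holds for all $i\le j$, where $j\ge1$.

Let $x\in B_{r_j}$. If $|y|\ge1$, then $|x-y|\ge(1+|y|)/8$. If $y\in W_i\setminus W_{i+1}$ with $i\le j-2$, then $|x-y|\ge2^{-i-3}$. Therefore
\[
\int_{W\setminus W_{j-1}}K(x-y)\,dy\le C\mu(W)+C\sum_{i=0}^{j-2}2^{i(n+s)}m_i\le C\eps\le\frac\delta2 .
\]
The last step holds for large $C_0$, since $\eps\le C$ and so $\eps\le C\eps^\gamma$. Inserting this in \eqref{cacc}, we get
\[
\frac\delta2\,m_{j+1}\le L(W\cap B_r,W_{j-1}\setminus B_r)\qquad\text{for }r_{j+1}<r<r_j .
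\]
We average over these $r$. For fixed $x$ and $y$, the set of $r$ with $|x|<r\le|y|$ has length at most $|x-y|$. Thus
\[
\frac\delta2\,m_{j+1}\le2^{j+2}\Lambda\int_{W_{j-1}}\int_{W_{j-1}}\frac{dx\,dy}{|x-y|^{n+s-1}}\le C2^jm_{j-1}^{1+\gamma},
\]
where we bounded the inner integral by the integral over a ball of measure $m_{j-1}$ centred at $y$. Since $k\gamma\ge1$, it follows that
\[
m_{j+1}\le C\,\frac{\eps^\gamma}{\delta}\,\eps\,2^{-k(j+1)}\le\eps\,2^{-k(j+1)}
\]
if $C_0$ is large. This proves \eqref{induction}, and so $|W\cap B_{1/2}|=0$.
\end{proof}

The choice $D=E$ gives a statement about one set, of the kind proved in \cite{CRS10,LLN26}.

\begin{lemma}\label{lem-density}
There is $c_0=c_0(n,s,\Lambda)>0$ with the following property. Let $E$ be a $\phi$-subminimizer in $\Omega$, and let $B(x,r)\subset\Omega$ with $r^s\sup_{B(x,r)}\phi\le c_0$. If $|E\cap B(x,r/2)|>0$, then $\mu_{x,r}(E)\ge c_0$. Consequently, $|(\Omega\cap\spt E)\setminus E|=0$.
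\end{lemma}

\begin{proof}
Theorem \ref{thm-harnack} gives $\mu(\R^n)-\mu_{x,r}(E)\le\Lambda c_0+C\mu_{x,r}(E)^{(1-s)/n}$, which implies the first claim if $c_0$ is small. At a.e.\ $x\notin E$ the set $E$ has density zero. There $\mu_{x,r}(E)\to0$ as $r\to0$, so $x\notin\Omega\cap\spt E$.
\end{proof}

\subsection{Proof of Corollary \ref{cor-smp}}

\begin{proof}[Proof of Corollary \ref{cor-smp}]
Fix $r$ with $B(x,2r)\Subset\Omega$. For $0<\rho<r/2$, the sets $E':=E\cap B(x,\rho)$ and $D':=D\cap B(x,\rho)$ satisfy
\[
\int_{B_{2\rho}}|(E'+v)\cap D'|\,dv=|E'|\,|D'|>0 .
\]
Hence there are $v_j\to0$ with $|(E+v_j)\cap D\cap B(x,r/2)|>0$. For large $j$, the set $E+v_j$ is a $\phi_E(\cdot-v_j)$-subminimizer in $B(x,r)$. Apply Theorem \ref{thm-harnack} to $E+v_j$ and $D$. Since $\one_{E+v_j}\to\one_E$ in $L^1(\mu_{x,r})$ and $|E\cap D|=0$, in the limit we obtain
\[
\frac2\Lambda\int_{(E\cup D)^c}\frac{dy}{(r+|x-y|)^{n+s}}\le\sup_{B(x,r)}(\phi_E+\phi_D).
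\]
Now let $r\to0$. For the last statement of the corollary, take $D=F^c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-modulus}}

The sharp estimate comes from the following linear bound for the gap between two subminimizers.

\begin{proposition}\label{prop-gap}
Let $K$ be regular. There is $d_0=d_0(n,s,\Lambda)\in(0,1)$ such that the following holds. Let $E$ be a $\phi_E$-subminimizer and $D$ a $\phi_D$-subminimizer in $B_2$, with $|E\cap D|=0$. Suppose that $0\in\spt E$ and $d:=\dist(0,\spt D)\le d_0$. Then there are $x,y\in B_2$ with $|x-y|\le d$ and
\[
c\,\mu\big((E\cup D)^c\big)\le\phi_E(x)+\phi_D(y)+Cd .
\]
\end{proposition}

\begin{proof}
If $\spt E$ and $\spt D$ have a common point $x\in\overline{B_1}$, then the claim with $y=x$ follows from Corollary \ref{cor-smp}. So assume that they have none. The constant $d_0$ is chosen last, small enough for all the estimates below.

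\emph{Step 1: The points $x$ and $y$.} Let $\psi(z):=(1-|z|^2)_+^2$ and
\[
t:=\inf\Big\{\frac{|x'-y'|}{\psi(x')}:x'\in B_1\cap\spt E,\ y'\in\spt D\Big\}\le d .
\]
The numerators are bounded away from zero. So $t>0$, and the infimum is attained at a pair $(x,y)$ with $x\in B_1$ and $|x-y|\le d$. We have
\begin{equation}\label{apart}
|x'-y'|\ge t\psi(x')\qquad\text{for all }x'\in\spt E,\ y'\in\spt D .
\end{equation}
Put $\ell:=1-|x|^2$, $p:=\nabla\psi(x)$ and $e:=(y-x)/|y-x|$. Then $|p|\le4\ell$ and $y=x+t\ell^2e$. Since $\psi+2|\cdot|^2$ is convex,
\begin{equation}\label{semiconvex}
\psi(x+z)\ge\ell^2+p\cdot z-2|z|^2 .
\end{equation}
Define the linear map $Sz:=z+t(p\cdot z)e$ and the sets
\[
A:=E-x,\quad A':=D^c-y,\quad\Pi:=\{z:Sz\cdot e<0\},\quad\Pi':=\{z:z\cdot e<0\}.
\]

By \eqref{apart}, $B(x,t\ell^2)$ is an exterior ball of $D$ at $y$, with normal $-e$. The function $t\psi-|\cdot-y|$ is nonpositive on $\spt E$, vanishes at $x$, and is smooth near $x$, with gradient $e+tp\ne0$ at $x$. So $E$ has an exterior ball at $x$, with normal in the direction of $e+tp$. Note that $z\cdot(e+tp)=Sz\cdot e$. Lemma \ref{lem-EL} and \eqref{curv} now give
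\begin{equation}\label{sumEL}
\cK(\Pi\setminus A)-\cK(A\setminus\Pi)+\cK(A'\setminus\Pi')-\cK(\Pi'\setminus A')\le\frac{\phi_E(x)+\phi_D(y)}2,
\end{equation}
and all four terms on the left are finite.

\emph{Step 2: Two deformations.} Since $K$ is regular,
\begin{equation}\label{Klip}
|K(z')-K(z)|\le C\frac{|z'-z|}{|z|}K(z)\qquad\text{if }|z'-z|\le|z|/2 .
\end{equation}
Thus $|K(Sz)\det S-K(z)|\le C_1\ell tK(z)$ for some $C_1=C_1(n,s,\Lambda)$. Put $M:=4C_1/s$ and $T_\pm:=(1\mp M\ell t)S$. By homogeneity,
\[
K(T_\pm z)\det T_\pm=(1\mp M\ell t)^{-s}K(Sz)\det S .
\]
For small $d_0$, the choice of $M$ therefore yields
\begin{equation}\label{Tpm}
K(T_+z)\det T_+\ge K(z)\ge K(T_-z)\det T_- .
\end{equation}
To localize these maps, let $\rho:=\ell/(8+4M)$, $\zeta(z):=(1-|z|^2/\rho^2)_+$ and
\[
Y_\pm(z):=(\ell^2+p\cdot z)e\mp M\ell Sz,\qquad\Phi_\pm(z):=z-t\ell^2e+t\zeta(z)Y_\pm(z).
\]
In $B_\rho$ we have $|Y_\pm|\le C\ell^2$ and $|DY_\pm|\le C\ell$. Hence
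\begin{equation}\label{near-id}
|\Phi_\pm(z)-z|+|D\Phi_\pm(z)-I|\le Ct\qquad\text{for a.e.\ }z\in\R^n,
\end{equation}
and $\Phi_\pm$ are bi-Lipschitz maps of $\R^n$ onto itself.

\emph{Step 3: An inclusion.} We claim that, up to a null set,
\begin{equation}\label{inclusion}
A\subset\widetilde A:=\big(\Phi_+^{-1}(A')\setminus\Pi\big)\cup\big(\Phi_-^{-1}(A')\cap\Pi\big).
\end{equation}
Observe that $y+\Phi_\pm(z)=x+z+t\zeta(z)Y_\pm(z)$. For $|z|\ge\rho$, the claim thus follows from $|E\cap D|=0$. Let $0<|z|<\rho$ and choose the sign so that $\pm Sz\cdot e\ge0$. With $q:=\ell^2+p\cdot z\ge\ell^2/2$ and $|Sz|\le2|z|$, we get
\[
|Y_\pm(z)|\le\big(q^2+4M^2\ell^2|z|^2\big)^{1/2}\le q+4M^2|z|^2 .
\]
By \eqref{semiconvex}, it follows that
\[
\zeta(z)|Y_\pm(z)|\le q+4M^2|z|^2-\tfrac12(8+4M)^2|z|^2<\psi(x+z).
\]
If $x+z\in\spt E$, then \eqref{apart} shows that $y+\Phi_\pm(z)\notin\spt D$. This proves \eqref{inclusion}.

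\emph{Step 4: Change of variables.} In $B_\rho$ we have $\Phi_\pm(z)-T_\pm z=-t\rho^{-2}|z|^2Y_\pm(z)$, and so
\[
|\Phi_\pm(z)-T_\pm z|\le Ct|z|^2,\qquad|D\Phi_\pm(z)-T_\pm|\le Ct|z| .
\]
Outside $B_\rho$ we have $\Phi_\pm(z)=z-t\ell^2e$ and $\ell\le C\min\{|z|,1\}$. Put $k_\pm(z):=K(\Phi_\pm(z))\det D\Phi_\pm(z)$. In both regions, \eqref{Klip} and \eqref{Tpm} give
\begin{equation}\label{kpm}
k_+\ge\big(1-Ct\min\{|z|,1\}\big)K,\qquad k_-\le\big(1+Ct\min\{|z|,1\}\big)K .
\end{equation}
The same formulas show that $\Phi_\pm(z)\cdot e$ and $Sz\cdot e$ have the same sign outside
\[
Z:=\{z:|Sz\cdot e|\le Ct|z|\min\{|z|,1\}\}.
\]
By \eqref{slab}, $\cK(Z)\le Ct$. Outside $Z$, the set $\Phi_+^{-1}(A'\setminus\Pi')$ coincides with $\widetilde A\setminus\Pi$, the set $\Phi_-^{-1}(\Pi'\setminus A')$ with $\Pi\setminus\widetilde A$, and the set $\Phi_-^{-1}(A'\cap\Pi')$ with $\widetilde A\cap\Pi$. Changing variables and using \eqref{kpm} and \eqref{cutoff}, we obtain
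\[
\cK(A'\setminus\Pi')\ge\cK(\widetilde A\setminus\Pi)-Ct,\qquad\cK(\Pi'\setminus A')\le\cK(\Pi\setminus\widetilde A)+Ct .
\]
Together with \eqref{sumEL} and \eqref{inclusion}, this gives
\begin{equation}\label{gain}
\Lambda^{-1}\big(\mu(\widetilde A)-\mu(A)\big)\le\cK(\widetilde A\setminus A)\le\frac{\phi_E(x)+\phi_D(y)}2+Ct .
\end{equation}

By \eqref{near-id}, the maps $\Phi_\pm$ change $\mu$-measures by a factor of at most $1+Ct$, and so does the translation by $y-x$. Since $\mu(Z)\le Ct$, we get
\[
\mu(D^c-x)\le\mu(A')+Ct\le\mu(\widetilde A)+Ct .
\]
Finally, as $|x|<1$,
\[
\mu(D^c-x)-\mu(A)=\mu\big((E\cup D)^c-x\big)\ge2^{-n-s}\mu\big((E\cup D)^c\big).
\]
Since $t\le d$, the claim follows from \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-modulus}]
Let $B(x,r)\Subset\Omega$. By Lemma \ref{lem-level}, $\{u>a\}$ is a $0$-subminimizer in $B(x,r)$ for all large $a$. Moreover, $\mu_{x,r}(\{u>a\})\to0$ as $a\to\infty$. By Lemma \ref{lem-density}, $u$ is essentially bounded from above in $B(x,r/2)$. The same applies to $-u$.

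Now let $x,y\in\Omega$ and $u_*(y)<b<a<u^*(x)$. Put $E:=\{u>a\}$ and $D:=\{u<b\}$. Then $x\in\spt E$, $y\in\spt D$ and $(E\cup D)^c=\{b\le u\le a\}$. By Lemma \ref{lem-level}, we may take $\phi_E=\lambda(f-a)$ and $\phi_D=\lambda(b-f)$.

If $y=x$, then Corollary \ref{cor-smp} gives
\[
\lambda(a-b)+\frac2\Lambda\int_{\{b\le u\le a\}}\frac{dz}{|x-z|^{n+s}}\le0 .
\]
This is impossible under either assumption in \ref{mod-a}. Hence $u^*=u_*$ in $\Omega$. This function is both upper and lower semicontinuous and equals $u$ a.e., which proves \ref{mod-a}.

For \ref{mod-b}, we may assume that $u_*(y)<u^*(x)$. Apply Proposition \ref{prop-gap} after scaling $B(x,R)$ to $B_2$. Since $\mu_{x,R/2}$ is comparable to $\mu_{x,R}$, for $|x-y|\le d_0R/2$ we obtain
\[
cR^{-s}\mu_{x,R}(\{b\le u\le a\})\le\lambda\,\omega(|x-y|)-\lambda(a-b)+CR^{-1-s}|x-y| .
\]
Let $a\uparrow u^*(x)$ and $b\downarrow u_*(y)$.
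\end{proof}

\subsection{Proof of Corollary \ref{cor-lip}}

\begin{proof}[Proof of Corollary \ref{cor-lip}]
Let $u$ be the minimizer. Fix $B=B(x_0,r)$ with $B(x_0,2r)\Subset\Omega$, and put $a_0:=\esssup_Bu$ and $b_0:=\essinf_Bu$. For $a<a_0$, Lemma \ref{lem-density} gives $\mu_{x_0,2r}(E_a)\ge c_0$, where $E_a:=\{u>a\}$. Hence $E:=\{u\ge a_0\}$ has positive measure.

Exhaust $\Omega$ by sets $\Omega_j\Subset\Omega$ with bounded classical perimeters. Then $P(\Omega\setminus\Omega_j)\to0$, by interpolation between $L^1$ and $BV$. So \eqref{sub} with $A=E_a\cap\Omega_j$ gives in the limit $L(E_a\cap\Omega,E_a^c)\le L(\Omega,E_a\setminus\Omega)$. Letting $a\uparrow a_0$ and using $P(\Omega)<\infty$, we get
\[
L(E\cap\Omega,E^c)\le L(\Omega,E\setminus\Omega).
\]
As $|E|>0$, this forces $|E\setminus\Omega|>0$. In the same way, $|\{u\le b_0\}\setminus\Omega|>0$.

Choose a smooth connected open set $V\Subset\R^n\setminus\overline\Omega$ that meets both $\{u\ge a_0\}$ and $\{u\le b_0\}$ in positive measure. For $b_0\le b<a\le a_0$, apply the Poincar\'e inequality on $V$ to $\min\{\max\{u,b\},a\}$. Since $\nabla u$ is bounded on $V$, this gives
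\[
a-b\le C'\,|V\cap\{b<u<a\}|,
\]
where $C'$ does not depend on $a$ and $b$. By Theorem \ref{thm-modulus}\ref{mod-b} with $R=r$, there is $C''$ such that $u^*(x)-u_*(y)\le C''|x-y|$ for all $x,y\in B$ with $|x-y|\le r/C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-cheeger}}

In this subsection $K$ is homogeneous, $\Omega$ is as in Theorem \ref{thm-cheeger}, and $\phi\colon\R^n\to\R$ is concave. By a \emph{solution} we mean a minimizer of $\cF_\phi$ among the subsets of $\Omega$ that has positive measure. By Lemmas \ref{lem-obstacle} and \ref{lem-density}, a solution $E$ is a $\phi$-subminimizer in $\R^n$ and agrees with $\spt E$ up to a null set. We always use this compact representative.

Let $G$ be a compact convex set with nonempty interior, let $y\in\partial G$, and let $\nu$ be an outer normal of a supporting hyperplane at $y$. Put $\Sigma:=\{\theta:|\theta|=1,\ \theta\cdot\nu<0\}$ and $\beta_y(\theta):=\max\{r\ge0:y+r\theta\in G\}$. In polar coordinates, \eqref{curv} becomes
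\begin{equation}\label{convexcurv}
H_G(y)=\frac2s\int_\Sigma\beta_y(\theta)^{-s}K(\theta)\,d\theta .
\end{equation}

\begin{lemma}\label{lem-hull}
The convex hull $G$ of a solution $E$ satisfies $H_G\le\phi$ on $\partial G$.
\end{lemma}

\begin{proof}
Write $y\in\partial G$ as a convex combination $\sum t_ix_i$ with $x_i\in E$ and $t_i>0$. A supporting hyperplane at $y$ contains every $x_i$. By Lemma \ref{lem-EL}, $H_G(x_i)\le H_E(x_i)\le\phi(x_i)$. Since $\beta_y\ge\sum t_i\beta_{x_i}$ and $r\mapsto r^{-s}$ is convex and decreasing, \eqref{convexcurv} gives $H_G(y)\le\sum t_i\phi(x_i)\le\phi(y)$.
\end{proof}

In the next lemma, $E$ need not be convex or even connected.

\begin{lemma}\label{lem-mink}
Let $E$ be a solution. Let $G\supset E$ be compact and convex, with $H_G\le\phi$ on $\partial G$ and $|G\setminus E|>0$. Then there is $\sigma>0$ with the following property. If $0<t<1$ and $E_t:=(1-t)E+tG$ has an exterior ball at $z\in E_t$, then
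\[
H_{E_t}(z)\le\phi(z)-\sigma t(1-t).
\]
\end{lemma}

\begin{proof}
Write $z=(1-t)x+ty$ with $x\in E$ and $y\in G$, and let $\nu$ be the normal of the ball. The set $E_t$ contains $(1-t)E+ty$ and $(1-t)x+tG$. So $E$ and $G$ have exterior balls with normal $\nu$ at $x$ and $y$, respectively. In particular, $H_E(x)\le\phi(x)$ and $H_G(y)\le\phi(y)$. Put
\[
A:=E-x,\qquad A':=G-y,\qquad A_t:=E_t-z=(1-t)A+tA',
\]
and $\Pi:=\{w:w\cdot\nu<0\}$. Then $0\in A\cap A'$, and $A'\subset\overline\Pi$ by convexity. Since $A_t\supset(1-t)A$, homogeneity gives
\begin{equation}\label{upper}
\cK(A_t\setminus\Pi)\ge(1-t)^{-s}\cK(A\setminus\Pi)\ge(1-t)\cK(A\setminus\Pi).
\end{equation}

In $\Pi$ we argue along rays. For $\theta\in\Sigma$, let $\beta:=\beta_y(\theta)$ and $I:=\{r>0:r\theta\notin A\}$, and define $\alpha=\alpha(\theta)$ by
\[
\alpha^{-s}=s\int_Ir^{-1-s}\,dr .
\]
As $H_E(x)$ and $H_G(y)$ are finite, we have $0<\alpha,\beta\le d:=\diam G$ for a.e.\ $\theta$. The sets $I$ and $(\alpha,\infty)$ have the same $r^{-1-s}dr$-measure. Hence, for every bounded nondecreasing $g$,
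\begin{equation}\label{bathtub}
\int_Ig(r)r^{-1-s}\,dr\le\int_\alpha^\infty g(r)r^{-1-s}\,dr .
\end{equation}
The set $A_t$ contains $r\theta$ for $0\le r\le t\beta$, and it contains $((1-t)r+t\beta)\theta$ whenever $r\theta\in A$. So $I_t:=\{r>0:r\theta\notin A_t\}$ is contained in $(1-t)I+t\beta$. Using \eqref{bathtub} with $g(r)=\big(r/((1-t)r+t\beta)\big)^{1+s}$, and then the uniform convexity of $r^{-s}$ on $(0,d]$, we find that
\begin{align*}
s\int_{I_t}r^{-1-s}\,dr&\le s\int_I\frac{(1-t)\,dr}{((1-t)r+t\beta)^{1+s}}\le\big((1-t)\alpha+t\beta\big)^{-s}\\
&\le(1-t)\alpha^{-s}+t\beta^{-s}-c\,d^{-2-s}t(1-t)(\alpha-\beta)^2 .
\end{align*}
Multiply by $2K(\theta)/s$ and integrate over $\Sigma$. Together with \eqref{curv}, \eqref{convexcurv} and \eqref{upper}, this gives
\[
H_{E_t}(z)\le(1-t)H_E(x)+tH_G(y)-c\,d^{-2-s}t(1-t)\int_\Sigma(\alpha-\beta)^2\,d\theta .
\]
By concavity, the first two terms on the right add up to at most $\phi(z)$.

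It remains to bound the last integral from below. Since $I\supset(d,\infty)$, the inequality \eqref{bathtub} with $g(r)=\min\{r,d\}^{n+s}$ gives $\int_{(0,d)\setminus I}r^{n-1}\,dr\ge\alpha^n/n$. Thus $|E|\ge\frac1n\int_\Sigma\alpha^n\,d\theta$, while $|G|=\frac1n\int_\Sigma\beta^n\,d\theta$. Therefore
\[
|G\setminus E|\le d^{n-1}\int_\Sigma|\alpha-\beta|\,d\theta .
\]
By the Cauchy--Schwarz inequality, we can take $\sigma=c\,d^{-2n-s}|G\setminus E|^2$.
\end{proof}

We now slide the sets $E_t$ against the solution of an obstacle problem.

\begin{proposition}\label{prop-slide}
Let $E$ be a solution. Let $G$ be compact and convex, with $E\subset G\subset\overline\Omega$ and $H_G\le\phi$ on $\partial G$. Then $|G\setminus E|=0$.
\end{proposition}

\begin{proof}
Suppose not, and let $\sigma$ and $E_t$ be as in Lemma \ref{lem-mink}. The compact sets $E_t\subset G$ move continuously in the Hausdorff distance from $E_0=E$ to $E_1=G$. Choose a closed ball $B$ in the interior of $G$ with $B\cap E=\emptyset$. Since $E_t\supset(1-t)x+tG$ for any $x\in E$, there is $0<\tau<1/2$ such that
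\begin{equation}\label{tau}
\dist(E_t,B)>\tau\ \text{ for }t<\tau,\qquad B\subset E_t\ \text{ for }t>1-\tau .
\end{equation}
Fix a continuous $\eta\not\equiv0$, supported in $B$, with $0\le\eta\le\sigma\tau(1-\tau)$.

For $0<\eps<\tau$, let $U_\eps:=\{w:\dist(w,G)<\eps\}$. Let $F_\eps$ minimize $\cF_{\phi+\eps-\eta}$ among the sets $F$ with $E\subset F\subset U_\eps$. By Lemma \ref{lem-obstacle}, $D:=F_\eps^c$ is an $(\eta-\phi-\eps)$-subminimizer in $U_\eps$. We claim that the continuous function
\[
\delta(t):=\dist(E_t,\spt D)
\]
is positive on $[0,1]$. On $E$ we have $\phi+(\eta-\phi-\eps)=-\eps<0$, so Corollary \ref{cor-smp} gives $\delta(0)>0$. Choose $0<\eps'<\eps$ such that $|\phi(z)-\phi(w)|<\eps$ whenever $z\in G$ and $|z-w|<\eps'$. By continuity, it suffices to rule out that $0<\delta(t)<\eps'$ for some $0<t<1$.

In that case, take $z\in E_t$ and $w\in\spt D$ with $|z-w|=\delta(t)$. Then $w\in U_\eps$, and the ball with diameter $[z,w]$ is an exterior ball of $E_t$ at $z$ and of $D$ at $w$. For $0\le\kappa<1$, the set $E_t+\kappa(w-z)$ misses $\spt D$. Letting $\kappa\to1$, we get $|(E_t-z)\cap(D-w)|=0$. By the definition of the curvature, and then by Lemmas \ref{lem-mink} and \ref{lem-EL},
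\[
0\le H_{E_t}(z)+H_D(w)\le\phi(z)-\sigma t(1-t)+\eta(w)-\phi(w)-\eps .
\]
Thus $\eta(w)>\sigma t(1-t)$, which forces $w\in B$ and $t\notin[\tau,1-\tau]$. Since $0<\dist(w,E_t)<\tau$, this contradicts \eqref{tau}. The claim follows.

Taking $t=1$, we conclude that $G\subset F_\eps\subset U_\eps$ up to a null set. Hence $F_\eps\to G$ in $L^1$ as $\eps\to0$. We have $\cF_{\phi+\eps-\eta}(F_\eps)\le\cF_{\phi+\eps-\eta}(E)$ and $\eta=0$ on $E$. By lower semicontinuity,
\[
\cF_\phi(G)+\int_B\eta\,dx\le\cF_\phi(E).
\]
Since $|G\setminus\Omega|=0$, this contradicts the minimality of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cheeger}]
Let $E$ and $E'$ be solutions, possibly equal. By \eqref{submod}, $E\cup E'$ is a solution. By Lemma \ref{lem-hull}, its convex hull $G$ satisfies $H_G\le\phi$ on $\partial G$. Proposition \ref{prop-slide} gives $E=G=E'$, which proves \ref{ch-a}.

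Let $h$ be the infimum of $P(E)/|E|$ over the subsets of $\Omega$ of positive measure. Along a minimizing sequence, $P$ is bounded and, by \eqref{iso}, the measures stay away from zero. So a Cheeger set exists. The Cheeger sets are exactly the solutions for $\phi\equiv h$, and \ref{ch-b} follows from \ref{ch-a}.

For a constant $\kappa>h$, the minimum of $\cF_\kappa$ is negative. So for every $\kappa\ge h$ there is exactly one solution $C_\kappa$ for $\phi\equiv\kappa$, and $C_h=C_\Omega$. The curvature bound in \ref{ch-c} is necessary by Lemma \ref{lem-EL}. Conversely, suppose that it holds, and let $\kappa:=P(\Omega)/|\Omega|\ge h$. Proposition \ref{prop-slide} with $G=\overline\Omega$ gives $C_\kappa=\Omega$. Thus $\min\cF_\kappa=\cF_\kappa(\Omega)=0$, so $\kappa=h$. This proves \ref{ch-c}.

Finally, let $\kappa_j\to\kappa$ in $[h,\infty)$. Since $P(C_{\kappa_j})\le\kappa_j|C_{\kappa_j}|$, the sets $C_{\kappa_j}$ are precompact in $L^1$, and by \eqref{iso} their measures stay away from zero. Every limit is a solution for $\phi\equiv\kappa$ and hence equals $C_\kappa$. So $\kappa\mapsto|C_\kappa|$ is continuous. Comparison with $\Omega$ gives $\kappa|\Omega\setminus C_\kappa|\le P(\Omega)$. Therefore every $v\in[|C_\Omega|,|\Omega|)$ equals $|C_\kappa|$ for some $\kappa\ge h$. Any subset of $\Omega$ of measure $v$ whose perimeter is at most $P(C_\kappa)$ minimizes $\cF_\kappa$, and so it is the convex set $C_\kappa$. The case $v=|\Omega|$ is trivial. This proves \ref{ch-d}.
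\end{proof}

\end{document}
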